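\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
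\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Simple weight modules]{On simple weight modules over arbitrary\\ finite dimensional Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite dimensional complex Lie algebra we classify the simple weight modules having a nonzero finite dimensional weight space. In the algebraic case they are in bijection with triples consisting of a linear form on the nilpotent radical, a simple weight module over a Weyl algebra, and a simple weight module over a reductive stabilizer, subject to one convexity condition. All these modules are realized as generalized oscillator representations. Their characters are expressed through those of the reductive case, which were determined by Mathieu.
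\end{abstract}
\maketitle

\noindent{\bf 2020 Math. Subj. Class.:} 17B10, 17B35, 17B81

\section{Introduction and description of results}

L\"u, Mazorchuk and Zhao \cite[Theorems 5 and 6]{LMZ} classified the simple weight modules with a nonzero finite dimensional weight space over the conformal Galilei algebras in one spatial dimension. These algebras are semidirect products of $\mathfrak{sl}_2$ with certain abelian or Heisenberg algebras. In this paper we solve the same problem for all finite dimensional Lie algebras.

Let us recall what is known. The reductive case was settled by Fernando \cite{Fe} and Mathieu \cite{Mt}; the latter also reduced the characters to those of category $\mathcal O$. For an arbitrary algebra, Dimitrov, Mathieu and Penkov \cite{DMP} showed that simple weight modules come by parabolic induction from cuspidal ones. This leaves open the description of cuspidal modules over non-reductive algebras. To our knowledge, classifications have so far been obtained only for special non-reductive families. Besides \cite{LMZ}, these include Schr\"odinger algebras \cite{D,LLW}, symplectic oscillator algebras \cite{LZ} and current algebras \cite{La}. For characters of highest weight modules over truncated current algebras see \cite{CT,CHZ}. We do not consider modules all of whose nonzero weight spaces are infinite dimensional. Their classification is largely open even for simple Lie algebras, see \cite{GHN}.

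We work over $\C$ and put $\Z_+=\{0,1,\dots\}$, $\N=\{1,2,\dots\}$. Let $G=L\ltimes N$ be a connected linear algebraic group with $L$ reductive and $N$ unipotent. Let $T\subset L$ be a maximal torus. The Lie algebras are denoted by $\g=\fl\ltimes\n$ and $\ft$, and $\Lambda\subset\ft^*$ is the character lattice of $T$. A \emph{weight module} is a module $V=\bigoplus_\mu V_\mu$ on which $\ft$ is diagonalizable. We call it \emph{finite} if all $V_\mu$ are finite dimensional. For a simple finite weight module $V$ put
\[
\Delta(V)=\{\alpha\ne0\mid\text{some $x\in\g_\alpha$ is injective on }V\},\qquad C(V)=\Q_{\ge0}\Delta(V).
\]
Here $\Q_{\ge0}\Delta$ is the cone generated by $\Delta$; similarly, $\Z_+\Delta$ is the monoid.

We extend each $f\in\n^*$ by zero on $\fl$. Put $\Sigma_f=\{\alpha\mid f(\n_\alpha)\ne0\}$ and $\Gamma=\Gamma_f=\Z\Sigma_f$. Let $T_f\subset L_f$ be the stabilizers of $f$ in $T$ and $L$. Thus $T_f$ has character group $\Lambda/\Gamma$ and Lie algebra $\ft_f=\Gamma^\perp$. We call $f$ \emph{admissible} if
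\begin{itemize}
\item[(A1)] $\Z_+\Sigma_f=\Gamma$;
\item[(A2)] no root of $\fl$ vanishes on $\ft_f$, and $f([\n^{\ft_f},\n^{\ft_f}])=0$, where $\n^{\ft_f}$ is the centralizer of $\ft_f$ in $\n$.
\end{itemize}
In this case $\fl_f$ is reductive with Cartan subalgebra $\ft_f$ (Lemma~\ref{stab}).

The group $T_f$ grades $\g$ by $\Lambda/\Gamma$. A \emph{graded module} over a graded subalgebra containing $\ft_f$ will mean a module with a compatible $\ft^*/\Gamma$-grading, such that $\ft_f$ acts by $\mu|_{\ft_f}$ in degree $\mu+\Gamma$. The group generated by the degrees of $\fl_f$ is generated by the degrees of simple root vectors, so it embeds in $\ft_f^*$. Hence a graded $\fl_f$-module is simple as soon as it is graded simple. Moreover, to grade a simple weight $\fl_f$-module is the same as to lift one fixed weight of it to $\ft^*/\Gamma$.

Let $\g(f)$ be the radical of the form $f([\,\cdot\,,\cdot\,])$ on $\g$; we use the same notation for subalgebras. Let $S_f$ be the sum of the $\ft_f$-weight spaces of nonzero weight in $\g/\g(f)$. This space is symplectic, so its degrees, with multiplicities, can be written as
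\[
\pm\beta_1+\Gamma,\ \dots,\ \pm\beta_n+\Gamma,\qquad\beta_i\in\Lambda .
\]
Fix one form $f$ in each $T$-orbit of admissible forms, and fix the $\beta_i$ for it. A \emph{datum} is a triple $(f,a,X)$ in which
\begin{itemize}
\item $f$ is one of the fixed forms;
\item $a=(a_1,\dots,a_n)$, where each $a_i$ is $\Z_+$, or $-\N$, or a coset $c+\Z$ with $c\in\C\setminus\Z$ (in the last case $a_i$ is called \emph{generic});
\item $X$ is a graded simple finite weight $\fl_f$-module;
\end{itemize}
and the following condition holds:
\begin{equation}\label{star}
-\sum_i r_i\beta_i|_{\ft_f}\notin C(X)\qquad\text{for all }0\ne r\in R_a .
\end{equation}
Here $R_a=\{r\in\Z^n\mid r_i+a_i\subset a_i\text{ for all }i\}$. The modules $X$ are those classified in \cite{Fe,Mt}. In \eqref{action} below we define, by explicit operators, a $\g$-module $M(f,a,X)$ for each datum. Our main result is the following.

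\begin{theorem}\label{main}
\begin{enumerate}[$($i$)$]
\item Each $M(f,a,X)$ is a simple finite weight module, and
\[
\dim M(f,a,X)_\mu=\sum_{c\in a_1\times\dots\times a_n}\dim X_{\mu-\sum_i(c_i+\frac12)\beta_i+\Gamma}\,.
\]
\item Every simple weight $\g$-module with a nonzero finite dimensional weight space is isomorphic to some $M(f,a,X)$.
\item $M(f,a,X)\cong M(f',a',X')$ if and only if $f=f'$, $a=a'$, and $X\cong X'$ as graded modules.
\end{enumerate}
\end{theorem}

The choice of the $\beta_i$ only affects the labelling. Replacing $\beta_i$ by $-\beta_i$ replaces $a_i$ by $-1-a_i$, and changing $\beta_i$ modulo $\Gamma$ shifts the grading of $X$. When $\Gamma=0$ and all $a_i=\Z_+$, the formula in (i) becomes
\[
\ch M(f,a,X)=\ch X\cdot\prod_{i=1}^n\frac{e^{\beta_i/2}}{1-e^{\beta_i}} .
\]
It extends the characters given by \cite[Theorems 2 and 4]{LMZ}.

The next result removes the assumption that the Lie algebra is algebraic.

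\begin{theorem}\label{general}
Let $\g'$ be any finite dimensional Lie algebra, with Cartan subalgebra $\fc$. There is an abelian algebra $\fz$ of derivations of $\g'$ such that $\g=\fz\ltimes\g'$ is of the above form and the following hold.
\begin{enumerate}[$($i$)$]
\item The restrictions of the $M(f,a,X)$ to $\g'$ are exactly the simple $\g'$-modules which are sums of generalized $\fc$-weight spaces, one of them being nonzero and finite dimensional. The generalized $\fc$-weight spaces coincide with the $\ft$-weight spaces.
\item Two such $\g$-modules have isomorphic restrictions if and only if they differ by tensoring with a character of $\g/\g'$.
\end{enumerate}
\end{theorem}

One can also take weights with respect to a smaller torus. Let $C(f,a,X)\subset\Q\Lambda$ be the preimage, under restriction to $\ft_f$, of the cone generated by $C(X)$ and all $\sum r_i\beta_i|_{\ft_f}$ with $r\in R_a$.

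\begin{corollary}\label{small}
Let $\fa\subset\ft$ be a subspace. The simple $\fa$-diagonalizable $\g$-modules with a nonzero finite dimensional $\fa$-weight space are exactly those $M(f,a,X)$ for which no nonzero element of $C(f,a,X)$ vanishes on $\fa$.
\end{corollary}

Several ideas are borrowed. The cone $C(V)$ and the passage to a top component come from \cite{Fe,DMP}. Reduction to the stabilizer of a form on $\n$ is the Mackey method, in the form given by Duflo \cite{Du}; the oscillator homomorphism of \cite{LMZ} is an instance of it. Our operators are those of a coinduced module \cite{Bl}. We let them act on a different Fock space, as is done for Wakimoto modules \cite{FF}, and then form loop modules, as in \cite{CP}.

Section~\ref{s2} contains preliminaries and describes the modules whose cone is a vector space. In Section~\ref{s3} we construct $M(f,a,X)$ and prove Theorem~\ref{main}(i). The remaining proofs and some examples are in Section~\ref{s4}.

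\section{Preliminary results}\label{s2}

\subsection{Weight modules}\label{s2.1}

\begin{lemma}\label{basic}
Let $V$ be a simple weight $\g$-module.
\begin{enumerate}[$($i$)$]
\item If $0<\dim V_\lambda<\infty$ for some $\lambda$, then $V$ is finite.
\item An operator $p$ on $V$ with $(\ad p)^m\g=0$ in $\End V$ for some $m$ is injective or locally nilpotent.
\item If $V$ is finite, there is a finite set $\Phi$ such that
\[
\supp V+\Z_+\Delta(V)\subset\supp V\subset\Phi+\Z_+\Delta(V).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Dickson's lemma, $S(\g)_\alpha$ is finitely generated over $S(\g)_0$. Hence $U(\g)_\alpha=\sum_ju_jU(\g)_0$ with finitely many $u_j$, and $V_{\lambda+\alpha}=\sum_ju_jV_\lambda$. This proves (i). Claim (ii) holds because the vectors killed by powers of $p$ form a submodule.

The first inclusion in (iii) is clear. For the second, take a weight basis of $\g$ and put first its injective elements of nonzero weight. The remaining elements act locally finitely, so the ordered monomials in them map a given weight vector into a finite dimensional space. Now apply the PBW theorem.
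\end{proof}

The proof of (i) works for any grading of any finite dimensional Lie algebra by an abelian group. By (iii), an element $\gamma\in\Q\Lambda$ lies in $C(V)$ if and only if $\supp V$ contains a ray $\lambda+\Z_+m\gamma$ with $m\in\N$.

Call $\xi\in\ft$ \emph{rational} if $\Lambda(\xi)\subset\Q$. Such a $\xi$ gives a decomposition $\g=\g^-\oplus\g^0\oplus\g^+$ by the signs of the eigenvalues of $\ad\xi$. We use these superscripts also for subalgebras and quotients. The algebra $\g^0=\fl^0\ltimes\n^0$ is of the same kind as $\g$, with the same torus $T$. If the real parts of the eigenvalues of $\xi$ on $V$ are bounded above, let $V^\xi$ be the top eigenspace. By the usual argument with generalized Verma modules, $V\mapsto V^\xi$ is a bijection from the isomorphism classes of such simple weight modules to those of simple weight $\g^0$-modules. It preserves finiteness in both directions.

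Say that a rational $\xi$ is \emph{adapted} to a finitely generated cone $C\subset\Q\Lambda$ if it is negative on $C\setminus(-C)$ and zero on $C\cap(-C)$. Adapted elements always exist. If $\xi$ is adapted to $C(V)$, then $V^\xi$ is defined. By Lemma~\ref{basic}(ii), $\Delta(V^\xi)=\Delta(V)\cap\ker\xi$. Therefore $C(V^\xi)=C(V)\cap(-C(V))$ is a vector space.

\subsection{Nilpotent algebras}
We use the following facts from \cite[\S\S1.12, 4.7, 6.1, 6.2]{Di}. Let $f\in\n^*$. If $(\n_j)$ is a full flag of ideals, then $\sum_j\n_j(f)$ is a polarization of $f$ (Vergne's polarization). For any polarization $\fp$, the annihilator $I(f)$ of $\Ind_\fp^\n\C_f$ is a maximal ideal of $U(\n)$ which does not depend on $\fp$. The map $f\mapsto I(f)$ commutes with automorphisms of $\n$, and it induces a bijection from $\n^*/N$ onto the set of maximal ideals.

By Mostow \cite{Mo}, every linear algebraic group has a Levi subgroup, and each reductive subgroup can be conjugated into it by the unipotent radical. Applying this to $D\ltimes N$ and to its point stabilizers gives:
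\begin{itemize}
\item[(F)] If a reductive group $D$ acts on $\n$ by automorphisms and preserves a coadjoint orbit, then its fixed points in this orbit form a single nonempty $N^D$-orbit.
\end{itemize}

Let $\cA_k$ be the Weyl algebra with generators $q_i,\partial_i$, $1\le i\le k$.

\begin{lemma}\label{normal}
Let $\n$ be graded by a finitely generated abelian group $B$. Let $f\in\n^*$ have degree zero, that is, vanish on all components of nonzero degree.
\begin{enumerate}[$($i$)$]
\item There is a graded surjection $\rho\colon U(\n)\to\cA_k$ with kernel $I(f)$, where the $q_i,\partial_i$ are homogeneous and their degrees are those of $\n/\n(f)$, such that for $x\in\n$
\begin{equation}\label{triang}
\rho(x)=p_0(q_1,\dots,q_k)+\sum_{i=1}^kp_i(q_1,\dots,q_{i-1})\partial_i,\qquad p_0(0)=f(x),
\end{equation}
with polynomials $p_i$.
\item Each graded maximal ideal of $U(\n)$ equals $I(f')$ for some $f'$ of degree zero. If it contains $x-f(x)$ for all $x\in\n$ of degree zero, then it equals $I(f)$.
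\end{enumerate}
\end{lemma}

\begin{proof}
(i) We follow Kirillov's induction. Homogeneous central elements in $\ker f$ can be factored out, and the case $\dim\n\le1$ is trivial. So assume that the centre is $\C z\ne\n$, with $\deg z=0$ and $f(z)=1$. Choose homogeneous $x,y$ with $[\n,y]=\C z$, $[x,y]=z$ and $f(x)=f(y)=0$. The centralizer $\n'$ of $y$ is a graded ideal, and $\n=\C x\oplus\n'$. As graded spaces, $\n/\n(f)\cong\n'/\n'(f)\oplus\C x\oplus\C y$.

Let $\rho'$ be the map for $\n'$, in the variables $q_2,\dots,q_k$. Define
\[
\rho(x)=\partial_1,\qquad\rho(u)=\sum_{j\ge0}\frac{q_1^j}{j!}\,\rho'\bigl((\ad x)^ju\bigr)\quad(u\in\n').
\]
This is a graded homomorphism satisfying \eqref{triang}, and $\rho(y)=q_1$. Its image contains $q_1,\partial_1$, hence also every $\rho'(u)$, so $\rho$ is onto. A polarization $\fp$ of $f|_{\n'}$ is a polarization of $f$. The $\cA_k$-module $\C[\partial_1]\otimes\Ind_\fp^{\n'}\C_f$ pulls back to $\Ind_\fp^\n\C_f$. As $\cA_k$ is simple, $\ker\rho=I(f)$.

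(ii) The first claim is (F) for $D=\Hom(B,\C^*)$. The second follows from the condition on $p_0(0)$ in \eqref{triang}, applied to $f'$.
\end{proof}

\begin{lemma}\label{centre}
Let $A$ be a $\Lambda$-graded quotient of $U(\n)$ with centre $Z$. Suppose that, in some larger graded algebra, the nonzero homogeneous elements of $Z$ are invertible, and that together with their inverses they generate a group algebra $K=\bigoplus_{\gamma\in\Gamma}\C z^\gamma$, where $\Gamma\subset\Lambda$ and $\deg z^\gamma=\gamma$. Then the map
\[
U(\n)\to\bar A=AK/(z^\gamma-1\mid\gamma\in\Gamma)
\]
is onto, and its kernel is $I(f)$ for some $f$ with $\Gamma_f=\Gamma$.
\end{lemma}

\begin{proof}
Surjectivity is clear. The algebra $\bar A$ is $\Lambda/\Gamma$-graded, and each map $(AK)_\alpha\to\bar A_{\alpha+\Gamma}$ is bijective. The centre of $AK$ is $K$, so the centre of $\bar A$ is $\C$. By Engel's theorem, every nonzero ideal of $\bar A$ meets the centre. Thus $\bar A$ is simple. By Lemma~\ref{normal}(ii), the kernel is $I(f)$ with $\Gamma_f\subset\Gamma$.

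The ideal $I(f)$ is $\Lambda/\Gamma_f$-graded. If $Z_\gamma\ne0$, then some element of $U(\n)_\gamma$ is a nonzero scalar modulo $I(f)$, so $\gamma\in\Gamma_f$. Hence $\Gamma_f=\Gamma$.
\end{proof}

\subsection{Modules whose cone is a vector space}
For a $\ft^*/\Gamma$-graded space $E$ put
\[
\cL(E)=\bigoplus_{\mu\in\ft^*}E_{\mu+\Gamma}\,e^\mu ,
\]
and let $\ft$ act on the $\mu$-th summand by $\mu$. If $E$ is a $\Lambda/\Gamma$-graded algebra, then $\cL(E)$ is a $\Lambda$-graded algebra. If $E$ is a graded module over a $T$-stable subalgebra of $\g$, then this subalgebra acts on $\cL(E)$: an element $x$ of weight $\alpha$ sends $we^\mu$ to $(xw)e^{\mu+\alpha}$.

\begin{proposition}\label{periodic}
Let $Y$ be a simple finite weight $\g$-module such that $C(Y)$ is a vector space. There is a form $f\in\n^*$, which may be replaced by any $T$-conjugate, with the following properties.
\begin{enumerate}[$($i$)$]
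\item Condition {\rm(A1)} holds and $[\fl,\fl]f=0$. The $\ft_f$-weights of $\n/\n(f)$, with multiplicities, are $\pm b_1,\dots,\pm b_k$, where the $b_i$ are linearly independent.
\item $Y\cong\cL(\bar Y)$, where $\bar Y$ is a graded simple module over $(\ft_f+[\fl,\fl])\ltimes\n$ which is killed by $I(f)$.
\item Any system of homogeneous Weyl generators of $U(\n)/I(f)$ acts on $\bar Y$ by bijections.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: periodicity.} The monoid $\Pi=\Z_+\Delta(Y)$ is a group. So $\dim Y_\mu$ is $\Pi$-periodic, and $\supp Y$ is a finite union of $\Pi$-cosets. Suppose a homogeneous operator of degree $\alpha$ is injective or surjective. Then a positive multiple of $\alpha$ lies in $\Pi$. Each sequence $\dim Y_{\mu+j\alpha}$ is thus monotone and periodic, so the operator is bijective. We deduce:
\begin{itemize}
\item[$(\dagger)$] If $p$ is homogeneous and $[w,p]=1$ for some operator $w$, then $p$ is not locally nilpotent.
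\end{itemize}
Indeed, $p^jv=0$ implies $p^{j-1}(pwv+jv)=0$, and by induction on $j$ we get $v\in pY$. A locally nilpotent $p$ would therefore be surjective, hence bijective, which is absurd.

\emph{Step 2: the centre.} Let $A$ be the image of $U(\n)$ in $\End Y$ and let $Z$ be its centre. Then $[\g,Z]\subset Z$, so Lemma~\ref{basic}(ii) applies to the elements of $Z$. Suppose that some homogeneous $0\ne z\in Z$ is locally nilpotent. Its iterated commutators with weight vectors of $\g$ span, together with $z$, a finite dimensional $\ad\g$-stable subspace of $Z$. If they were all locally nilpotent, their common kernel would be a nonzero proper submodule. So, after changing $z$, there is a weight vector $x\in\g$ such that $[x,z]\in Z$ is bijective. Then $w=[x,z]^{-1}x$ contradicts $(\dagger)$.

Hence all nonzero homogeneous elements of $Z$ are bijective. The same holds in the algebra $K$ generated by them and their inverses. An element of $K_0$ has an eigenvalue, so $K_0=\C$. Therefore $K=\bigoplus_{\gamma\in\Gamma}\C z^\gamma$ is the group algebra of a subgroup $\Gamma\subset\Lambda$. Let $f$ be given by Lemma~\ref{centre}. Rescaling the $z^\gamma$ by characters of $\Gamma$ replaces $f$ by its $T$-conjugates. Put $\bar Y=Y/\sum_\gamma(z^\gamma-1)Y$. Each map $Y_\mu\to\bar Y_{\mu+\Gamma}$ is bijective.

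\emph{Step 3: independence.} Homogeneous Weyl generators of $\bar A$ lift to elements $q_i,\partial_i\in AK$ of degrees $\pm\beta_i\in\Lambda$ satisfying the same relations, and $AK=K\otimes\cA_k$. As $[\g,AK]\subset AK$, Lemma~\ref{basic}(ii) and Step 1 show that all $q_i,\partial_i$ are bijective. This proves (iii).

Suppose $\gamma=\sum r_i\beta_i\in\Gamma$ with $r_i\in\Z$. Then $p=z^{-\gamma}\prod q_i^{r_i}$ has degree zero, and $p^{-1}q_i\partial_ip=q_i\partial_i+r_i$. Taking traces on a weight space gives $r_i=0$. So the $b_i=\beta_i|_{\ft_f}$ are linearly independent.

\emph{Step 4: condition} (A1). Use the generators of Lemma~\ref{normal}, and let $\Psi$ be the set of weights of the image of $\n$ in $A$. By Step 3, the monomials allowed in \eqref{triang} have distinct degrees in $\Lambda/\Gamma$. So for $\alpha\in\Psi$ the space $\rho(\n_\alpha)$ is spanned by one monomial. We say that $\alpha$ has \emph{type} $0$ if this monomial is $q^m$. We say it has \emph{type} $i$ if the monomial is $q^m\partial_i$, in which case $m_j=0$ for $j\ge i$. Each type $i\ge1$ occurs, as otherwise $q_i$ would be central. Note also that
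\begin{equation}\label{scalar}
x\in\n_\gamma\ \text{ acts on $Y$ as }f(x)z^\gamma\qquad(\gamma\in\Gamma).
\end{equation}

Suppose (A1) fails. Then some rational $\eta\in\ft$ is nonnegative, but not identically zero, on $\Sigma_f$. Choose rational $\eta_i\in\ft_f$ with $b_j(\eta_i)=\delta_{ij}$. Adding $c\eta_i$ to $\eta$ subtracts $c$ from its values on all weights of type $i$. It does not change the values on $\Sigma_f$, nor on the weights of types $1,\dots,i-1$. Doing this for $i=1,\dots,k$ in turn, we arrange that the minimum of $\eta$ on the weights of type $i$ is $0$ for every $i\ge1$.

We claim that now $\eta\ge0$ on $\Psi$. If not, take $\alpha$ of type $0$ with $\alpha(\eta)<0$ whose monomial $q^m$ has $(m_k,\dots,m_1)$ lexicographically least. Then $m\ne0$, since otherwise $\alpha\in\Sigma_f$. Pick $i$ with $m_i>0$, and a weight $\alpha'$ of type $i$ with $\alpha'(\eta)=0$ and monomial $q^{m'}\partial_i$. Since
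\[
[q^{m'}\partial_i,q^m]=m_i\,q^{m+m'}/q_i\ne0,
\]
the weight $\alpha+\alpha'$ contradicts the choice of $\alpha$.

The set $\Psi$ is stable under the Weyl group of $\fl$. So the average $\bar\eta$ of $\eta$ over this group is central in $\fl$, is nonnegative on $\Psi$, and is positive at some point of $\Psi$. For each eigenvalue $c$ of $\bar\eta$ on $Y$, the eigenspaces with eigenvalues in $c+\Q_{>0}$ span a proper submodule, so they vanish. Thus $\n_\alpha Y=0$ whenever $\alpha(\bar\eta)>0$, a contradiction. This proves (A1).

\emph{Step 5: invariance.} By (A1) and \eqref{scalar}, $K\subset A$. The root vectors of $\fl$ therefore act on the domain $K$ by locally nilpotent derivations. Such derivations kill units, so $[\fl,\fl]$ commutes with $K$. Let $x\in[\fl,\fl]$ and $u\in\n$ be weight vectors with $[x,u]\in\n_\gamma$, $\gamma\in\Gamma$. By \eqref{scalar}, the $[\fl,\fl]$-invariant element $f([x,u])z^\gamma$ lies in $[[\fl,\fl],A]$. It is zero by complete reducibility. Hence $[\fl,\fl]f=0$, and (i) is proved.

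The algebra $(\ft_f+[\fl,\fl])\ltimes\n$ commutes with $K$, and together with $\ft$ it spans $\g$. This gives (ii).
\end{proof}

\section{Oscillator representations}\label{s3}

Throughout this section $f$ is admissible, $\Gamma=\Gamma_f$, and $I(f)$ denotes the ideal of $U(\n)$.

\subsection{Stabilizers}
Let $H\subset L$ be the stabilizer of the orbit $Nf\subset\n^*$. Let $\fh$ be its Lie algebra, and $\fu$ the Lie algebra of its unipotent radical.

\begin{lemma}\label{stab}
The form $f$ is the only $T_f$-fixed point of $Nf$. The group $L_f$ is reductive, $\ft_f$ is a Cartan subalgebra of $\fl_f$, $\fh=\fl_f\ltimes\fu$, and $\fh\cap\ft=\ft_f$.
\end{lemma}

\begin{proof}
By (A2), $\n^{\ft_f}\subset\n(f)$, so the first claim follows from (F). It implies that $H\cap T=T_f$.

Luna's criterion \cite{Lu} states that if a reductive subgroup $D\subset L$ fixes $f$, then $Lf$ is closed if and only if $N_L(D)f$ is closed. Take $D=T_f^\circ$. Its centralizer is $T$ by (A2), and $Tf$ is closed by (A1). So $Lf$ is closed. Stabilizers of points with closed orbits are reductive \cite{Ms}, so $L_f$ is reductive. The toral subalgebra $\ft_f$ is self-centralizing in $\fl_f$, so it is a Cartan subalgebra.

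A Levi subgroup of $H$ containing $L_f$ fixes a point of $Nf$, by (F). This point must be $f$, so the Levi subgroup is $L_f$.
\end{proof}

Put $\n_1=\fu\ltimes\n$ and $\fk=\fh\ltimes\n=\fl_f\ltimes\n_1$. Choose $\ft'$ with $\ft=\ft_f\oplus\ft'$, and a $T_f$-stable subspace $\fm\subset\fl$ with
\begin{equation}\label{split}
\g=\fk\oplus\fm\oplus\ft' .
\end{equation}
Let $\rho\colon U(\n_1)\to\cA_k$ be given by Lemma~\ref{normal} for $f|_{\n_1}$ and $B=\Lambda/\Gamma$. Let $q_{k+1},\dots,q_n$ be a homogeneous basis of $\fm^*$. Write $\deg q_i=\beta_i+\Gamma$ for $1\le i\le n$. The next lemma shows that these $\beta_i$ can be used as the $\beta_i$ of the introduction, and we do so.

\begin{lemma}\label{degrees}
\begin{enumerate}[$($i$)$]
\item The degrees of $S_f$ are $\pm\beta_i+\Gamma$, $1\le i\le n$.
\item For each $i>k$ there is $j\ne i$ such that $\beta_j=\pm\beta_i$ on $\ft_f$.
\end{enumerate}
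\end{lemma}

\begin{proof}
Take orthogonal complements with respect to $f([\,\cdot\,,\cdot\,])$ on $\g$. We have $\fk=\n+\n^\perp$, so $\fk^\perp\subset\n^\perp\subset\fk$. Since $\fl_f\subset\g(f)$, the filtration $\g(f)\subset\fk^\perp\subset\fk\subset\g$ has factors $(\g/\fk)^*$, $\n_1/\n_1(f)$ and $\g/\fk\cong\fm\oplus\ft'$. By (A2), zero is not a $\ft_f$-weight of $\fm$, of $\fu$ or of $\n_1/\n_1(f)$. This gives (i).

The $\ft_f$-weights of $\fm\oplus\fu\cong\fl/(\ft+\fl_f)$ are symmetric under negation, because $\fl$ and $\fl_f$ are reductive. For $i>k$ the weight $-\beta_i$ occurs in $\fm$, so $\beta_i$ occurs in $\fm$ or in $\fu$. In the first case we are done. In the second, note that $x\mapsto xf$ embeds $\fu$ in $\n f\cong\n/\n(f)$, which is a subquotient of $\n_1/\n_1(f)$. So we find a suitable $j\le k$.
\end{proof}

\begin{lemma}\label{osc}
We have $\ker\rho\cap U(\n)=I(f)$. The map $\rho$ extends to a graded homomorphism $\rho\colon U(\fk)\to\cA_k$ with
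\[
\rho(h)=\sum_{i\le k}\beta_i(h)q_i\partial_i+\frac12\sum_{i\le n}\beta_i(h)\qquad(h\in\ft_f).
\]
\end{lemma}

\begin{proof}
A flag of ideals of $\n_1$ passing through $\n$ gives Vergne polarizations $\fp\subset\fp_1$ in $\n$ and $\n_1$. So $I(f)$ kills the generator of $\Ind_{\fp_1}^{\n_1}\C_f$. As $[\n_1,I(f)]\subset I(f)$, it kills the whole module. Since $I(f)$ is maximal, the first claim follows.

The group $L_f$ fixes $f|_{\n_1}$, so it acts rationally on $\cA_k$. All derivations of $\cA_k$ are inner. As $L_f$ is reductive, the map $\fl_f\to\operatorname{Der}\cA_k=\cA_k/\C$ has an $L_f$-equivariant linear lift $\omega\colon\fl_f\to\cA_k$. Equivariance shows that $\omega$ is graded and that $[\omega(x),\omega(y)]=\omega([x,y])$. So $\omega$ extends $\rho$ to $\fk$.

For $h\in\ft_f$ put $\sigma(h)=\sum_{i\le k}\beta_i(h)(q_i\partial_i+\frac12)$. Then $\omega(h)-\sigma(h)$ is a scalar. Let $h$ be rational with all $\beta_i(h)\ne0$. The eigenvectors of $h$ in $\cA_k$ with positive eigenvalues generate a proper left ideal, and modulo this ideal $\sigma(h)\equiv-\frac12\sum_{i\le k}|\beta_i(h)|$. This congruence singles out $\sigma(h)$ in $\omega(h)+\C$. Its right hand side is invariant under the Weyl group of $\fl_f$, since the $\pm\beta_i$, $i\le k$, are the weights of the $\fl_f$-module $\n_1/\n_1(f)$. So the linear form $\omega-\sigma$ on $\ft_f$ is Weyl group invariant, and it extends to a character of $\fl_f$. The same holds for $\sum_{i>k}\beta_i$, which is minus the trace on $\g/\fk$. It remains to modify $\omega$ by a character.
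\end{proof}

\subsection{Construction of the modules}\label{s3.2}
Let $a$ and $X$ be as in the definition of a datum. Let $P_a$ be the simple $\cA_n$-module with basis $q^c$, $c\in a_1\times\dots\times a_n$. The action is by the usual formulas, and monomials outside this range are zero. Give $q^c$ the degree $\sum_i(c_i+\frac12)\beta_i+\Gamma$.

Write $P_a=F\otimes P'$, where $P'$ involves the variables with $i\le k$ and $F$ the others. Let $\fk$ act on $P'$ through $\rho$, and on $X$ through $\fk/\n_1=\fl_f$. Put
\[
W=P'\otimes X,\qquad E=F\otimes W=P_a\otimes X .
\]
Since $\rho(U(\n_1))=\cA_k$, every $\fk$-submodule of $W$ has the form $P'\otimes X'$ with $X'$ an $\fl_f$-submodule. So $W$ is simple.

Say that a rational $\xi\in\ft_f$ \emph{matches} $a$ if $\beta_i(\xi)$ is negative, positive or zero according as $a_i$ is $\Z_+$, $-\N$ or generic.

\begin{lemma}\label{finite}
Condition \eqref{star} holds if and only if all homogeneous components of $E$ are finite dimensional. In that case:
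\begin{enumerate}[$($i$)$]
\item the $\beta_i|_{\ft_f}$ with $a_i$ generic are linearly independent, and all such $i$ satisfy $i\le k$;
\item every $\xi$ adapted to $C(f,a,X)$ lies in $\ft_f$, matches $a$, and is bounded above on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Lambda/\Gamma\to\ft_f^*$ has finite kernel, so we may use $\ft_f$-weight spaces in place of homogeneous components. If \eqref{star} fails, then $\sum r_i\beta_i+\nu=0$ on $\ft_f$ for some $0\ne r\in R_a$ and $\nu\in\Z_+\Delta(X)$. For a weight $\lambda$ of $X$, the nonzero spaces $q^{c+jr}\otimes X_{\lambda+j\nu}$, $j\in\Z_+$, then all have the same weight.

Conversely, an infinite dimensional weight space involves infinitely many exponents $c$. The corresponding weights of $X$ lie in $\Phi+\Z_+\Delta(X)$ with $\Phi$ finite. By Dickson's lemma, the difference of two of these exponents violates \eqref{star}.

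Claim (i) follows from \eqref{star} and Lemma~\ref{degrees}(ii). Put $C=C(f,a,X)$. The space $C\cap(-C)$ contains $\Gamma$ and all $\beta_i$ with $a_i$ generic. By \eqref{star}, it contains no $\beta_i$ with $a_i$ non-generic. This gives (ii).
\end{proof}

From now on $(f,a,X)$ is a datum, and $\xi$ is as in Lemma~\ref{finite}(ii). Consider a homogeneous formal series $\sum_mq^mc_m$ in the variables $q_{k+1},\dots,q_n$, with $c_m\in U(\fk)$. Suppose that the term $q^mc_m$ does not kill a given vector of $F\otimes W$. The exponents $m_i$ with $a_i=-\N$ are bounded, as these $q_i$ are locally nilpotent. The $\xi$-degree of $c_m$ is bounded above, as $\xi$ is bounded above on $W$. By homogeneity, the remaining exponents are bounded too. Thus:
\begin{itemize}
\item[(C)] Homogeneous series act on $E$. A given vector is killed by all series of a given degree and of sufficiently high order.
\end{itemize}
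This action respects products, and commutators with the $\partial_i$, $i>k$.

By \eqref{split}, for $x\in\g$ there are unique power series $y_x,v_x,h_x$ in $u\in\fm$, with values in $\fk$, $\fm$, $\ft'$ respectively, such that
\begin{equation}\label{coord}
x=e^{-\ad u}\,y_x(u)+\frac{1-e^{-\ad u}}{\ad u}\,v_x(u)+h_x(u).
\end{equation}
They depend $T_f$-equivariantly on $x$. So for $x\in\g_\alpha$ they are homogeneous of degree $\alpha+\Gamma$. Put $\partial_{v_x}=\sum_{i>k}q_i(v_x)\partial_i$. We define $M=M(f,a,X)$ to be $\cL(E)$ with the action
\begin{equation}\label{action}
x\cdot we^\mu=\bigl(y_x+\partial_{v_x}+\mu(h_x)\bigr)w\;e^{\mu+\alpha}\qquad(x\in\g_\alpha).
\end{equation}

To see that this is a representation, write the elements of $G$ near the identity as $g\exp(u)\exp(\tau)$, with $g\in HN$, $u\in\fm$ and $\tau\in\ft'$. By \eqref{coord}, the left invariant vector field of $x\in\g_\alpha$ is $e^{\alpha(\tau)}(y_x+\partial_{v_x}+\partial_{h_x})$. Here elements of $\fk$ stand for left invariant fields on $HN$. These expressions therefore satisfy the relations of $\g$. By (C) we may apply them to $we^{\mu(\tau)}$, and this gives \eqref{action}.

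For $x\in\ft'$ we have $(y_x,v_x,h_x)=(0,0,x)$, and for $x\in\ft_f$ we have $(x,[u,x],0)$. By Lemma~\ref{osc}, it follows that $M_\mu=E_{\mu+\Gamma}e^\mu$. So $M$ is a finite weight module with the character stated in Theorem~\ref{main}(i). For $x\in\n$ we have $(y_x,v_x,h_x)=(e^{\ad u}x,0,0)$.

\subsection{Top components}

\begin{lemma}\label{top}
Let $\xi\in\ft_f$ be any rational element such that the $\beta_i|_{\ft_f}$ with $\beta_i(\xi)=0$ are linearly independent. Let $\cA^\xi$ be the Weyl algebra in the corresponding variables.
\begin{enumerate}[$($i$)$]
\item We have $\fl_f^0=\ft_f+[\fl^0,\fl^0]$ and $\fk^0=\fl_f^0\ltimes\n^0$.
\item There is a graded surjection $\rho^\xi\colon U(\n^0)\to\cA^\xi$ with kernel $I(f|_{\n^0})$, such that $\rho^\xi(x)=f(x)$ for $x\in\n_\gamma$, $\gamma\in\Gamma$. If $\xi$ matches $a$, then $\n^0$ acts on $(P')^\xi$ through $\rho^\xi$.
\item If $\xi$ matches $a$, the action of $\n^0$ on $P_a^\xi$ through $\rho^\xi$ extends to a graded action of $\fk^0$ with the following property. For every datum $(f,a,X)$ with $\xi$ bounded above on $X$,
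\[
M(f,a,X)^\xi\cong\cL(P_a^\xi\otimes X^\xi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{degrees}(ii), $\fm^0=0$. So $\g^0=\fk^0\oplus\ft'$ as graded spaces. No root of $\fl$ lies in $\Gamma$, so $\fh$ contains all root vectors of $\fl^0$. Thus $\fh^0=\ft_f+[\fl^0,\fl^0]$ is reductive. Its nilpotent ideal $\fu^0$ lies in $\ft_f$, and is therefore zero.

(ii) For $x\in\n^0=\n_1^0$, obtain $\rho^\xi(x)$ from \eqref{triang} by deleting all monomials which involve a variable with $\beta_i(\xi)\ne0$. Take any $a$ matched by $\xi$. The factors of a deleted monomial commute, and one of them has positive $\xi$-degree. So the monomial kills $(P')^\xi$, and $x$ acts on this faithful $\cA^\xi$-module by $\rho^\xi(x)$. Hence $\rho^\xi$ is a homomorphism. It is onto, because $\rho$ is onto and the $\xi$-degree zero part of $U(\n_1)$ lies in $U(\n^0)+U(\n_1)\n_1^+$.

If $x\in\n_\gamma$, $\gamma\in\Gamma$, then by linear independence only the constant term $f(x)$ survives. Lemma~\ref{normal}(ii) now identifies the kernel.

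(iii) The space $F^\xi$ is spanned by one monomial $\varphi$. Let $x\in\fk^0$ be a weight vector. Then $(y_x,v_x,h_x)$ equals $(x,0,0)$ at $u=0$, and the linear part of $v_x$ is the $\fm$-component of $[u,x]$.

If $m\ne0$ and $q^m\varphi\ne0$, then $q^m$ has negative $\xi$-degree. So $h_x$ and the nonconstant terms of $y_x$ kill $\varphi\otimes W^\xi$. Among the terms of $\partial_{v_x}$, only multiples of $q_i\partial_i$ can act nontrivially on $\varphi$. We have $q_i\partial_i\varphi=-\varphi$ if $a_i=-\N$, and $q_i\partial_i\varphi=0$ otherwise. Hence $\partial_{v_x}\varphi=\chi(x)\varphi$, where $\chi$ is the trace of $\fk^0$ on $(\g/\fk)^-$. The module $P_a^\xi=\C_\chi\otimes(P')^\xi$ has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(i)}
It remains to prove that $M$ is simple. Let $M'\ne0$ be a submodule, and let $\xi$ be as in Lemma~\ref{finite}(ii). By Lemma~\ref{osc}, the Weyl algebra $\bar A=U(\n)/I(f)$ acts on $W$. Let $\mathcal R$ be the result of applying $\cL$ to the span of the homogeneous series in $\bar A[[q_{k+1},\dots,q_n]]$. Let $\mathcal R_j\subset\mathcal R$ be the ideal of series of order at least $j$. Then
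\[
\mathcal R/\mathcal R_1=\cL(\bar A),\qquad\mathcal R_1/\mathcal R_2=\cL(\bar A\otimes\fm^*).
\]
By (C), $\mathcal R$ acts on $M$. The algebra $U(\n)$ acts through the homomorphism $\psi\colon U(\n)\to\mathcal R$ given by $\psi(x)=(e^{\ad u}x)e^\alpha$ for $x\in\n_\alpha$.

Let $\mathcal R'\subset\mathcal R$ be the graded subalgebra of elements preserving $M'$. It contains the image of $\psi$. By (C), its homogeneous components are closed in the topology defined by the $\mathcal R_j$. In Steps 1--3 we show that $\mathcal R'=\mathcal R$.

\emph{Step 1: $\dim M'_\mu$ is $\Gamma$-periodic.} Let $\gamma\in\Sigma_f$, and take $x\in\n_\gamma$ with $f(x)=1$. By Lemma~\ref{top}(ii), $x-1$ kills $W^\xi$. As $W$ is simple and $\ad x$ is nilpotent on $\fk$, the operator $x-1$ is locally nilpotent on $W$. By (C), the series of degree zero without constant term act as a nilpotent ideal on each component of $E$. So $e^{\ad u}x$ is unipotent on each component, and $x$ is injective on $M$. Hence $\dim M'_\mu\le\dim M'_{\mu+\gamma}$, and (A1) gives the claim.

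It follows that if a homogeneous element of $\mathcal R'$ with degree in $\Gamma$ is invertible in $\mathcal R$, then its inverse lies in $\mathcal R'$.

\emph{Step 2: $\mathcal R'$ maps onto $\cL(\bar A)$.} Let $A$ be the image of $U(\n)$ in $\cL(\bar A)$. As $A$ maps onto $\bar A$, its centre is spanned by those $e^\gamma$ which lie in $A$. Let $\Gamma'\subset\Gamma$ be generated by these $\gamma$. Lemma~\ref{centre} gives a form $f'$ with $\Gamma_{f'}=\Gamma'$ and $I(f')\subset I(f)$. These ideals are maximal, hence equal. So $f'$ is a $T_f$-fixed point of $Nf$. By Lemma~\ref{stab}, $f'=f$ and $\Gamma'=\Gamma$.

Therefore $\cL(\bar A)$ is the localization of $A$ at the elements $e^\gamma\in A$. Each of them lifts to a homogeneous element of $\psi(U(\n))$, and such a lift is invertible in $\mathcal R$. Step 1 now gives the claim.

\emph{Step 3: $\mathcal R'\cap\mathcal R_1$ maps onto $\mathcal R_1/\mathcal R_2$.} By Step 2, the image is a graded $\cL(\bar A)$-subbimodule. As $\bar A$ is central simple, it equals $\cL(\bar A\otimes\fm_1^\perp)$ for a subspace $\fm_1\subset\fm$. Let $u\in\fm_1$. If a homogeneous $b\in U(\n)$ maps to zero in $A$, then $\psi(b)\in\mathcal R'\cap\mathcal R_1$. Evaluating its linear term at $u$ gives $[u,b]\in I(f)$. So $\ad u$ induces a derivation $\delta\colon A\to\bar A$. It extends to the localization $\cL(\bar A)$, which acts on $\bar A$ via $e^\alpha\mapsto1$.

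For $\gamma\in\Gamma$ the element $\delta(e^\gamma)$ is central in $\bar A$, so it is a scalar, and it is additive in $\gamma$. Write $\delta(e^\gamma)=\gamma(h)$ with $h\in\ft$. The derivation $\cL(\bar A)\to\bar A$ induced by $\ad(u-h)$ kills all $e^\gamma$. So it kills the ideal generated by the $e^\gamma-1$, which is the kernel of $\cL(\bar A)\to\bar A$. This means that $[u-h,I(f)]\subset I(f)$. The one-parameter group generated by $u-h$ then preserves $Nf$, so $u-h\in\fh$. By \eqref{split}, $u=0$. Thus $\fm_1=0$.

The algebra $\bigoplus_j\mathcal R_j/\mathcal R_{j+1}$ is generated by its terms with $j\le1$. Steps 2 and 3, together with closedness, give $\mathcal R'=\mathcal R$.

\emph{Step 4.} Since $M'$ is stable under all $e^\gamma$, we have $M'=\cL(E')$ for a graded subspace $E'\subset E$. This subspace is stable under homogeneous scalar series. By \eqref{action}, it is also stable under all $y_x+\partial_{v_x}$. The map $x\mapsto(y_x,v_x,h_x)$ is a $T_f$-equivariant power series with values in $\End\g$ and with constant term $1$. Inverting it, we express each homogeneous element of $\fk$, and each $\partial_i$ with $i>k$, as a combination of the $y_x+\partial_{v_x}$ with homogeneous scalar series as coefficients.

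So $E'$ is stable under $\fk$ and under $q_i,\partial_i$ for $i>k$. Hence $E'=F\otimes W'$ for a nonzero $\fk$-submodule $W'\subset W$. As $W$ is simple, $M'=M$.\qed

\smallskip
The support of $M$ lies in finitely many translates of $C(f,a,X)$, and it contains a ray in each direction of this cone. By Subsection~\ref{s2.1},
\begin{equation}\label{cone}
C(M(f,a,X))=C(f,a,X).
\end{equation}

\section{Classification of simple weight modules}\label{s4}

\subsection{Proof of Theorem~\ref{main}(ii)}
Let $V$ be a simple weight module with a nonzero finite dimensional weight space. It is finite by Lemma~\ref{basic}. Choose $\xi$ adapted to $C(V)$, and apply Proposition~\ref{periodic} to the $\g^0$-module $Y=V^\xi$. Extend the resulting form $f$ by zero on $\n^\pm$. Then (A1) holds, $\xi\in\ft_f$, and $[\fl^0,\fl^0]f=0$.

A root of $\fl$ vanishing on $\ft_f$ would be a root of $\fl^0$. This is impossible, as the coroots of $\fl^0$ lie in $\ft_f$. Also $\n^{\ft_f}\subset\n^0(f)$, by Proposition~\ref{periodic}(i). So $f$ is admissible, and we may assume that it is the fixed form in its $T$-orbit.

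As $[\fl^0,\fl^0]\subset\g(f)$, we have $S_f^0\cong\n^0/\n^0(f)$. By Proposition~\ref{periodic}(i), $\xi$ satisfies the hypothesis of Lemma~\ref{top}. Thus $\bar Y$ is a graded simple $\fk^0$-module, and $\n^0$ acts on it through $\rho^\xi$.

Choose a homogeneous common eigenvector in $\bar Y$ of the elements $q_i\partial_i\in\cA^\xi$, with eigenvalues $c_i$. The $q_i,\partial_i$ act bijectively, by Proposition~\ref{periodic}(iii), so $c_i\notin\Z$. Put $a_i=c_i+\Z$ for these $i$, and choose the other $a_i$ so that $\xi$ matches $a$. As an $\cA^\xi$-module,
\[
P_a^\xi\cong\cA^\xi\big/\textstyle\sum_i\cA^\xi(q_i\partial_i-c_i).
\]
So $X_0=\Hom_{\n^0}(P_a^\xi,\bar Y)$ is identified with the common eigenspace, and it is a nonzero graded module over $\fk^0/\n^0=\fl_f^0$. The evaluation map $P_a^\xi\otimes X_0\to\bar Y$ is a graded $\fk^0$-homomorphism. It is injective because $P_a^\xi$ is a simple $\n^0$-module with only scalar endomorphisms. It is surjective because $\bar Y$ is graded simple. Hence $X_0$ is a graded simple finite weight $\fl_f^0$-module.

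Let $X$ be the graded simple finite weight $\fl_f$-module with $X^\xi=X_0$. Each $\xi$-eigenspace of $P_a\otimes X$ is spanned by the images of $P_a^\xi\otimes X_0\cong\bar Y$ under finitely many homogeneous operators. So the components of $P_a\otimes X$ are finite dimensional, and $(f,a,X)$ is a datum by Lemma~\ref{finite}. By Lemma~\ref{top},
\[
M(f,a,X)^\xi\cong\cL(\bar Y)\cong V^\xi .
\]
Both $M(f,a,X)$ and $V$ are simple, so they are isomorphic.\qed

\subsection{Proof of Theorem~\ref{main}(iii)}
Only the ``only if'' part needs proof. Identify $M=M(f,a,X)$ with $M(f',a',X')$, and choose $\xi$ adapted to $C(M)$. By \eqref{cone} and Lemma~\ref{finite}, Lemma~\ref{top}(iii) applies to both data with this $\xi$.

An element $x\in\n_\gamma$, $\gamma\in\Gamma_f$, acts on $M^\xi$ as $f(x)e^\gamma$. By (A1) and Lemma~\ref{top}(ii), the image of $U(\n^0)$ in $\End M^\xi$ is $\cL(\cA^\xi)$. Its centre is $\bigoplus_{\gamma\in\Gamma_f}\C e^\gamma$. The same holds for $f'$. So $\Gamma_f=\Gamma_{f'}$, and the two families of operators $e^\gamma$ differ by a character $\kappa$ of this group. Then $f'=\kappa(\gamma)f$ on $\n_\gamma$. Thus $f$ and $f'$ are $T$-conjugate, which forces $f=f'$ and $\kappa=1$.

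Passing to the quotient by the $e^\gamma-1$, we get an isomorphism of graded $\fk^0$-modules
\[
P_a^\xi\otimes X^\xi\cong P_{a'}^\xi\otimes(X')^\xi .
\]
If $\beta_i(\xi)\ne0$, its sign determines $a_i$. Otherwise $a_i$ is the spectrum of $q_i\partial_i$. So $a=a'$. Applying $\Hom_{\n^0}(P_a^\xi,-)$ gives $X^\xi\cong(X')^\xi$, and hence $X\cong X'$, as graded modules.\qed

\subsection{Proof of Theorem~\ref{general} and Corollary~\ref{small}}
Let $Q\subset\fc^*$ be the group generated by the roots of $\g'$. The torus $\Hom(Q,\C^*)$ acts on $\g'$ by automorphisms, and its Lie algebra $\Hom(Q,\C)$ acts by derivations. By \cite{Mo}, the torus preserves some Levi decomposition $\g'=\fs\ltimes\fr$. Then $\fc=(\fc\cap\fs)\oplus(\fc\cap\fr)$, and $\fc\cap\fs$ is a Cartan subalgebra of $\fs$.

For $x\in\fc$ let $\delta_x\in\Hom(Q,\C)$ be evaluation at $x$. Let $\fz\subset\Hom(Q,\C)$ consist of the derivations which kill $\fs$. It contains $\delta_x$ for $x\in\fc\cap\fr$. In $\g=\fz\ltimes\g'$ put
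\[
\fl=\fz\oplus\fs,\qquad\ft=\fz\oplus(\fc\cap\fs),\qquad\n=\{x-\delta_x\mid x\in\fc\cap\fr\}\oplus\bigoplus_{\alpha\ne0}\fr_\alpha .
\]
The space $\n$ is spanned by $\ad$-nilpotent elements of the radical $\fz\ltimes\fr$. It is complementary there to $\fz$, which has no nonzero $\ad$-nilpotent elements. So $\n$ is the largest nilpotent ideal of $\g$, and $\g=\fl\ltimes\n$. As $\fz$ is the Lie algebra of a subtorus, $\g$ is of the required form. Moreover, $\ft\cong\Hom(Q,\C)$.

Let $V$ be a simple $\g'$-module as in (i). Its weights lie in one coset $\lambda+Q$. Its generalized weight spaces are finite dimensional, by the proof of Lemma~\ref{basic}(i). Let $\delta\in\fz$ act on $V_{\lambda+\alpha}$ by $\delta(\alpha)$. This makes $V$ a simple $\g$-module. It contains a $\ft$-eigenvector, so it is a weight module, and its weight spaces are the $V_{\lambda+\alpha}$.

Conversely, let $V$ be a simple finite weight $\g$-module. For $x\in\fc\cap\fr$, the element $x-\delta_x$ preserves the weight spaces. By Lemma~\ref{basic}(ii), it has a single eigenvalue on $V$. So the generalized $\fc$-weight spaces are the $\ft$-weight spaces. Every $\g'$-submodule is therefore $\fz$-stable, and $V$ is simple over $\g'$. Finally, the action of $\fz$ is determined by the $\g'$-module structure and by the character of $\fz$ on one weight space. Together with Theorem~\ref{main}, this proves Theorem~\ref{general}.

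A module as in Corollary~\ref{small} has finite dimensional $\fa$-weight spaces, again by the proof of Lemma~\ref{basic}(i). So it is a finite weight module. By Lemma~\ref{basic}(iii) and Dickson's lemma, restriction to $\fa$ has finite fibres on the support of a simple finite weight module $V$ if and only if no nonzero element of $C(V)$ vanishes on $\fa$. Now use \eqref{cone}.\qed

\subsection{Examples}

\begin{example}
Let $L=SL_2$ and let $\n$ be arbitrary. Condition (A2) forces $\Gamma=0$, so the admissible forms are the characters of the zero weight subalgebra $\n_0$. By \eqref{star}, $M(f,a,X)$ is a highest or lowest weight module, except in two cases. In the first, $n=0$ and $X$ is a dense $\mathfrak{sl}_2$-module. In the second, $n=1$, $a_1$ is generic and $X$ is finite dimensional.

For the centrally extended conformal Galilei algebra of spin $l\in\N-\frac12$, the form $f$ is the central charge. If $f\ne0$, then $\fl_f=\mathfrak{sl}_2$ and the $\beta_i$ are $-1,-3,\dots,-2l$. Their half sum is the shift $-\frac12(l+\frac12)^2$ of \cite[Theorem 2]{LMZ}. For $l\in\N$ and $f\ne0$, we get $\fl_f=\ft$, $n=2$ and $\beta_1=\beta_2=-2$. Thus $n=1$ occurs only for $l=\frac12$, and we recover \cite[Theorems 5 and 6]{LMZ}.
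\end{example}

\begin{example}
Let $\g=(\mathfrak{sl}_2\oplus\mathfrak{so}_2)\ltimes(\C^{2l+1}\otimes\C^2)$, $l\in\frac12\N$, be the centreless conformal Galilei algebra in two spatial dimensions. The roots of $\fl$ are $\pm\alpha=(\pm2,0)$. The weights of $\n$ are $(j,\pm1)$ with $j=2l,2l-2,\dots,-2l$.

A nonzero $f$ is admissible if and only if $\Sigma_f=\{\pm\gamma\}$ for some weight $\gamma=(j,1)$. Its $T$-orbit is determined by the product of its two nonzero coordinates. Here $\fl_f=\ft_f$, $n=2$ and $\beta_1=\beta_2=\alpha$. So the simple finite weight modules not killed by $\n$ are parametrized, without repetition, by $j$, an element of $\C^*$, a sign $\varepsilon$, and a coset $\lambda+\Z\gamma$. Their weights are the elements of $\lambda+\varepsilon i\alpha+\Z\gamma$, $i\in\Z_+$, with multiplicity $i+1$. These modules are neither bounded nor of highest weight for any ordering of the weights. No such modules exist in one spatial dimension.
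\end{example}

\end{document}
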